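\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propos}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\X}{\mathcal{X}^s_0}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Eigenfunction estimates in Lipschitz domains]{Sharp $L^p$ estimates for eigenfunctions of the Laplacian and of the fractional Laplacian in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

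\begin{abstract}
We study eigenfunctions and spectral clusters of $(-\Delta)^s$, $0<s\le1$, with Dirichlet conditions in a bounded Lipschitz domain of $\RN$. We prove (i)~H\"ormander's $L^\infty$ bound, up to the boundary, in every dimension; (ii)~the sharp $L^p$ bounds for all $2\le p\le\infty$ when $N=2,3,4$; (iii)~the sharp $L^p$ bounds for $p\ge4$ when $N\ge5$. For $s=1$ these estimates were obtained by Smith and Sogge for smooth boundaries. For $s<1$ they are new in smooth domains as well. The proof uses no parametrix. It combines finite differences along inward flows with a determinant inequality for a stress tensor.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the size of the solutions of
\begin{equation}\label{eq:EP}
\begin{cases}
(-\Delta)^s e=\lambda e&\text{in }\Omega,\\
e=0&\text{in }\RN\setminus\Omega,
\end{cases}
\end{equation}
when $\lambda$ is large. Throughout, $N\ge2$, the set $\Omega\subset\RN$ is open and bounded with Lipschitz boundary, and $s\in(0,1]$. Solutions are sought in
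\[
\X(\Omega):=\{u\in H^s(\RN):\ u=0\text{ a.e. in }\RN\setminus\Omega\}.
\]
For $s<1$ the operator is thus the restricted fractional Laplacian, and for $s=1$ it is the Dirichlet Laplacian.

Akagi, Schimperna, Segatti and Spinolo \cite{ASSS} showed that finite differences in the directions of the Lipschitz cone give regularity and spectral stability for this operator. The regularity theory in Lipschitz domains has since been developed much further \cite{BN,CFR,MY}. These are estimates at a fixed frequency. Applied to a normalized eigenfunction of frequency $k=\lambda^{1/2s}$, such estimates can give at best the Sobolev bound $\|e\|_{L^p}\le Ck^{N(1/2-1/p)}$, because they do not use the oscillation of $e$. Our goal is to find the true growth in $k$.

For $k\ge1$, let $\Pi_k$ be the orthogonal projection in $L^2(\Omega)$ onto the span of the eigenfunctions with $\lambda^{1/2s}\in[k,k+1]$. Functions in its range are called \emph{spectral clusters}. Set
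\begin{equation}\label{eq:gamma}
p_N:=\frac{2(N+2)}{N-1},\qquad
\gamma(p):=\begin{cases}
\frac{2(N-1)}3\big(\frac12-\frac1p\big)&\text{if }2\le p\le p_N,\\[3pt]
N\big(\frac12-\frac1p\big)-\frac12&\text{if }p_N\le p\le\infty,
\end{cases}
\end{equation}
so that $p_2=8$, $p_3=5$ and $p_4=4$. The main result is the following.

\begin{theorem}\label{t:main}
Let $\Omega\subset\RN$ be a bounded Lipschitz open set and let $s\in(0,1]$. Assume that either $N\in\{2,3,4\}$ and $2\le p\le\infty$, or $N\ge5$ and $4\le p\le\infty$. There is a constant $C=C(N,s,\Omega)$ such that
\begin{equation}\label{eq:main}
\|\Pi_ku\|_{L^p(\Omega)}\le Ck^{\gamma(p)}\|u\|_{L^2(\Omega)}
\qquad\text{for all }k\ge1\text{ and }u\in L^2(\Omega).
\end{equation}
\end{theorem}

Some comments on the statement:
\begin{itemize}
\item The exponent is optimal in all the cases covered, by Theorem~\ref{t:sharp} below. In dimensions $2$, $3$ and $4$ the problem is therefore completely solved in the class of Lipschitz domains. There is no logarithmic loss at $p=p_N$.
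\item No condition is imposed on the Lipschitz constant or on the billiard flow. In particular, all bounded convex domains and all Lipschitz polyhedra are included.
\item We do not settle the range $N\ge5$, $2<p<4$. There, interpolation gives the exponent $(N-2)(\frac12-\frac1p)$, which is larger than the lower bound $\gamma(p)$.
\end{itemize}

On closed manifolds, the optimal cluster estimates are due to H\"ormander \cite{Ho} for $p=\infty$ and to Sogge \cite{So88} for all $p$. In the presence of a smooth boundary, the $L^\infty$ bound was proved by Grieser \cite{Gr02} and Sogge \cite{So02}. Grieser \cite{Gr92} also observed that the whispering gallery modes of the disc violate the estimates of \cite{So88} for $p<8$. The closest predecessor of Theorem~\ref{t:main} is the following theorem of Smith and Sogge \cite{SS07}, which we quote for comparison only.

\begin{propos}\label{p:SS}
If $s=1$ and $\partial\Omega$ is smooth, then \eqref{eq:main} holds for $p\ge\max\{p_N,4\}$, and hence for all $p\ge2$ when $N\le4$.
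\end{propos}

Their result also covers manifolds and Neumann conditions, which we do not treat. Its proof reflects the domain across the boundary and builds wave packet parametrices for the resulting Lipschitz metric; see \cite{KST} for general Lipschitz metrics. Flattening a Lipschitz boundary produces coefficients that are only bounded and measurable, so this route is closed here. Planar polygons were treated in \cite{BFM}. For $s<1$, interior estimates were proved by Huang, Sire and Zhang \cite{HSZ}, and the sharp $L^p$ and $L^\infty$ estimates up to the boundary are listed as an open problem in \cite[\S1.5]{Zh}.

The first step towards Theorem~\ref{t:main} is a non-concentration estimate, which holds in every dimension. To our knowledge it is new for Lipschitz domains even when $s=1$.

\begin{theorem}[Non-concentration]\label{t:sup}
Let $\Omega$ and $s$ be as in Theorem~\ref{t:main}, and let $N\ge2$. If $u=\Pi_ku$, then for all $x\in\RN$ and $r>0$,
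\[
\|u\|_{L^2(B_r(x))}^2\le Cr\|u\|_{L^2(\Omega)}^2,
\qquad
\|u\|_{L^\infty(\Omega)}\le Ck^{\frac{N-1}2}\|u\|_{L^2(\Omega)},
\]
where $C=C(N,s,\Omega)$.
\end{theorem}

The two branches of \eqref{eq:gamma} correspond to concentration at a point and along a curved edge. The next statement, modelled on the examples in \cite{So88,Gr92}, shows that both occur for every $s$.

\begin{theorem}[Optimality]\label{t:sharp}
Let $N\ge2$, $s\in(0,1]$ and $2\le p\le\infty$.
\begin{itemize}
\item[i)] For every nonempty bounded Lipschitz open set there are $c>0$ and a sequence $k\to\infty$ along which $\|\Pi_k\|_{L^2\to L^p}\ge ck^{N(\frac12-\frac1p)-\frac12}$.
\item[ii)] The convex set $\Omega=\{(y,z)\in\R^2\times\R^{N-2}:|y|+|z|<1\}$ has a sequence of normalized eigenfunctions $e$, with frequencies $k\to\infty$, such that $\|e\|_{L^p}\ge ck^{\frac{2(N-1)}3(\frac12-\frac1p)}$.
\end{itemize}
\end{theorem}

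We now describe the method and its sources. To a cluster we associate a stress tensor $T=S-\frac14(\Delta\varrho)I$ with $S\ge0$. For $s<1$ we use the resolvent representation that appears in the virial identity of Boulenger, Himmelsbach and Lenzmann \cite{BHL}. The finite difference method of Savar\'e \cite{Sa} and of \cite{ASSS}, carried out uniformly in $k$, bounds $\dv T$ in $L^1$ at the scale of one wavelength. This is a Rellich estimate that requires no boundary traces. A Morawetz multiplier then gives Theorem~\ref{t:sup}, in the spirit of Perthame and Vega \cite{PV99}.

For Theorem~\ref{t:main} we project $T$ onto two-dimensional planes and estimate the integral of its determinant. This is a stationary counterpart of the interaction Morawetz inequalities for the Schr\"odinger equation \cite{CKSTT,CGT,PV09}. It is also related to Serre's inequality for positive tensors \cite{Se}, although $T$ is not positive: the pressure $-\frac14\Delta\varrho$ is the term that yields the estimate. When $s<1$ we must also know that the Fourier transform of a cluster is concentrated near a sphere, in a strong sense. We deduce this from finite differences of high order.

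The paper is organized as follows. In \S\ref{s:back} we rescale the problem and introduce $T$. In \S\ref{s:fd} we prove the finite difference estimates, and in \S\ref{s:sup} we prove Theorem~\ref{t:sup}. The Fourier concentration is obtained in \S\ref{s:off} and the determinant inequality in \S\ref{s:det}. Theorems~\ref{t:main} and~\ref{t:sharp} are proved in \S\ref{s:end} and \S\ref{s:sharp}.

\subsection{Notation}
Constants $C,c>0$ depend only on $N$, $s$, $\Omega$ and on the auxiliary exponents and cut-off functions that have been fixed. They never depend on $k$ or on the cluster. We also use the following notation:
\begin{itemize}
\item $\|\cdot\|_p$ and $\langle\cdot,\cdot\rangle$: the norm of $L^p(\RN)$ and the scalar product of $L^2(\RN)$. Functions on a domain are extended by zero.
\item $\hat f(\xi)=\int e^{-ix\cdot\xi}f(x)\dd x$, and $b(D)$: the Fourier multiplier with symbol $b$.
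\item $m(\xi)=|\xi|^{2s}$ and $H_0=m(D)$.
\item $\E(f,g)=\langle H_0^{1/2}f,H_0^{1/2}g\rangle$ and $\Q(f,g)=\E(f,g)-\langle f,g\rangle$. We write $\E(f)=\E(f,f)$ and $\Q(f)=\Q(f,f)$.
\item $C_b^\infty$: the smooth functions that are bounded together with all their derivatives.
\item $A:B=\sum A_{ij}B_{ij}$ and $A(a,b)=Aa\cdot b$, for matrices $A,B$ and vectors $a,b$.
\end{itemize}

\section{Background material: rescaling, inward flows and the stress tensor}\label{s:back}

\subsection{Rescaling}
Let $U=k\Omega$ and $\delta(x)=\dist(x,\RN\setminus U)$. Let $H$ be the self-adjoint operator in $L^2(U)$ defined by the form $\E$ on $\X(U)$. We denote by $\V$ the real span of its real eigenfunctions with eigenvalues in $[1,(1+1/k)^{2s}]\subset[1,1+3/k]$. A \emph{normalized cluster} is a function
\[
u\in\V\quad\text{with}\quad\|u\|_2^2\le k.
\]
If $f=\Pi_kf$ is real and $\|f\|_2=1$, then $u(x)=k^{-(N-1)/2}f(x/k)$ is a normalized cluster, and
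\begin{equation}\label{eq:scale}
\|f\|_p=k^{N(\frac12-\frac1p)-\frac12}\|u\|_p .
\end{equation}
Real and imaginary parts can be treated separately, so our task is to bound $\|u\|_p$ by a constant.

From now until the end of \S\ref{s:end}, $u$ is a normalized cluster and $w:=(H-1)u\in\V$. Thus
\begin{equation}\label{eq:w}
\Q(u,z)=\langle w,z\rangle\quad\text{for all }z\in\X(U),\qquad\|w\|_2\le3k^{-1/2}.
\end{equation}
We recall that the Dirichlet semigroup is dominated by the free one. In particular,
\begin{equation}\label{eq:heat}
|e^{-H}f|\le C(1+|\cdot|)^{-N-2s}*|f| .
\end{equation}

\begin{lemma}\label{l:basic}
For all $f\in\V$ we have $\|f\|_\infty+\|f\|_{H^s}+\|f\|_{H^{1/2}}\le C\|f\|_2$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:heat} and $f=e^{-H}(e^Hf)$. The second is immediate, and it implies the third if $s\ge1/2$.

Let $s<1/2$. We work in $\Omega$, with the corresponding operator $H_\Omega$. Borthagaray and Nochetto \cite{BN} proved that $H_\Omega^{-1}$ is bounded from $B^{1/2-s}_{2,1}(\Omega)$ to $B^{s+1/2}_{2,\infty}(\RN)$. By real interpolation with the Lax--Milgram estimate, it is bounded from $H^t(\Omega)$ to $H^{t+2s}(\RN)$ for $-s\le t<\frac12-s$.

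If $f=\Pi_kf$, then $\|f\|_{H^t(\Omega)}\le Ck^t\|f\|_2$ for $t=0,\pm s$, and hence for $|t|\le s$. Choose an integer $j$ such that $t=\frac12-2sj\in[-s,s]$. Applying the regularity estimate $j$ times, we get
\[
\|f\|_{H^{1/2}(\RN)}\le C\|H_\Omega^jf\|_{H^t(\Omega)}\le Ck^{1/2}\|f\|_2 .
\]
The claim follows by scaling.
\end{proof}

In particular, $\|w\|_q\le C$ for every $q\ge2$. Moreover, $\|u\|_q\le Ck^{1/2}$ for every $q\ge2$, so we may assume that $k$ is large whenever this is convenient.

\subsection{Inward flows}
There are $X_0\in C_c^\infty(\RN;\RN)$ and $\eps_0,r_0>0$ such that
\begin{equation}\label{eq:cone}
x+te\in\Omega\quad\text{whenever }x\in\overline\Omega,\ \ |e-X_0(x)|\le2\eps_0,\ \ 0<t\le r_0 .
\end{equation}
To obtain $X_0$, cover $\partial\Omega$ by finitely many Lipschitz charts and glue their inward vertical directions with a partition of unity. Near the boundary, the displacement $te$ is then a finite sum of small displacements, each lying in the inward cone of a chart. The error $e-X_0(x)$ is assigned to the direction with the largest weight. This gives \eqref{eq:cone}. We set $X_k(x)=X_0(x/k)$.

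Let $X\in C_b^\infty$ be a vector field with flow $\Phi_t$. The operator $A=X\cdot\nabla+\frac12\dv X$ generates the unitary group
\[
\U_tf=e^{-tA}f=(\det D\Phi_{-t})^{1/2}\,f\circ\Phi_{-t}.
\]
This group is strongly continuous on $H^\theta$ for $|\theta|\le1$, and $A$ maps $H^\theta$ to $H^{\theta-1}$ for $0\le\theta\le1$. Hence
\begin{equation}\label{eq:diff}
\|\U_tf-f\|_{H^{\theta-1}}\le C|t|\,\|f\|_{H^\theta}\qquad(|t|\le1,\ 0\le\theta\le1),
\end{equation}
where $C$ depends only on $\|X\|_{C^3}$. If $X=X_k$, then by scaling $\U_t$ is bounded on $H^s$ and on $L^\infty$, uniformly for $|t|\le2k$.

Property \eqref{eq:cone} has two consequences. First,
\begin{equation}\label{eq:inward}
\|X-X_k\|_\infty\le\eps_0\quad\Longrightarrow\quad\U_t\X(U)\subset\X(U)\ \text{ for all }t\ge0 .
\end{equation}
Second, if $X=X_k$ and $0<t\le ck$, then $\delta\ge\eps_0t$ on $\Phi_t(\overline U)$. Therefore, for $X=X_k$, $R>0$ and $k$ large depending on $R$,
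\begin{equation}\label{eq:push}
\U_tu=0\quad\text{on }\Sigma_R:=\{x\in\RN:\delta(x)<R\}\quad\text{for all }t\ge R/\eps_0 .
\end{equation}

\subsection{The stress tensor}
Let $s<1$. For $\tau>0$ we write $f_\tau=(\tau-\Delta)^{-1}f=G_\tau*f$, and we recall that
\begin{equation}\label{eq:G}
\|G_\tau\|_1=\tau^{-1},\qquad\|\nabla G_\tau\|_1\le C\tau^{-1/2},\qquad\big\||x|\nabla G_\tau\big\|_1\le C\tau^{-1}.
\end{equation}
Let $\dd\mu=\pi^{-1}\sin(\pi s)\,\tau^s\dd\tau$ on $(0,\infty)$. For $\alpha,\alpha'>0$ we have
\begin{equation}\label{eq:bal}
\alpha^s=\int\frac{\alpha\dd\mu}{\tau(\tau+\alpha)},\qquad
\kappa(\alpha,\alpha'):=\frac{\alpha^s-(\alpha')^s}{\alpha-\alpha'}=\int\frac{\dd\mu}{(\tau+\alpha)(\tau+\alpha')}.
\end{equation}
For a real, compactly supported $f\in H^s$ we define
\[
\varrho[f]=\int f_\tau^2\dd\mu,\qquad S[f]=\int\nabla f_\tau\otimes\nabla f_\tau\dd\mu,\qquad T[f]=S[f]-\tfrac14\big(\Delta\varrho[f]\big)I .
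\]
If $s=1$, we use the same definitions with $f_\tau=f$ and with the integral in $\tau$ omitted. By \eqref{eq:bal},
\begin{equation}\label{eq:trS}
\int\tr S[f]\dd x=s\,\E(f),\qquad\int\varrho[f]\dd x=s(2\pi)^{-N}\int|\xi|^{2s-2}|\hat f|^2\dd\xi .
\end{equation}
The last integral is finite because $N\ge2$. Hence $S[f]$ and $\varrho[f]$ are integrable and nonnegative. The pairing $\int\nabla X:T[f]$ means $\int\nabla X:S[f]-\frac14\int\varrho[f]\Delta\dv X$. When $f=u$ we simply write $\varrho$, $S$ and $T$.

\begin{lemma}\label{l:virial}
For $f$ as above and $X\in C_b^\infty$,
\begin{gather}
\Big|\int\nabla X:T[f]\Big|\le C\|\nabla X\|_{C^2}\|f\|_{H^s}^2,\label{eq:Tbound}\\
\E(\U_tf)-\E(f)=-2\int_0^t\!\!\int\nabla X:T[\U_{t'}f]\dd x\dd t' .\label{eq:virial}
\end{gather}
\end{lemma}

\begin{proof}
In \eqref{eq:Tbound}, the term containing $S[f]$ is controlled by \eqref{eq:trS}. The other term is obvious if $s=1$. If $s<1$, we use $\|f_\tau^2\|_1\le\tau^{-2}\|f\|_2^2$ for $\tau\ge1$. For $\tau<1$ we use $\|\Delta(f_\tau^2)\|_1\le C\tau^{-1}\|f\|_2^2$, which follows from \eqref{eq:G} and
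\begin{equation}\label{eq:lap}
\Delta(f_\tau^2)=2|\nabla f_\tau|^2+2f_\tau(\tau f_\tau-f).
\end{equation}

By density, it is enough to prove \eqref{eq:virial} for $f\in C_c^\infty$. We must then show that $\E(Af,f)=\int\nabla X:T[f]$. For a smooth, rapidly decreasing $h$, an integration by parts gives
\[
\langle\nabla Ah,\nabla h\rangle=\int\nabla X:\nabla h\otimes\nabla h-\frac14\int h^2\Delta\dv X .
\]
This is the claim for $s=1$. If $s<1$, we use \eqref{eq:bal} and the skew-symmetry of $A$ to get
\[
\E(Af,f)=-\int\langle Af,f_\tau\rangle\dd\mu=\int\langle(\tau-\Delta)f_\tau,Af_\tau\rangle\dd\mu=\int\langle\nabla f_\tau,\nabla Af_\tau\rangle\dd\mu .
\]
It remains to apply the previous identity with $h=f_\tau$.
\end{proof}

\section{Estimates on finite differences along inward flows}\label{s:fd}

The first estimate says that the total force acting on a normalized cluster is bounded.

\begin{lemma}\label{l:force}
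For every vector field $Z\in C_b^\infty$ we have $\big|\int\nabla Z:T\big|\le C\|Z\|_{C^3}$.
\end{lemma}

\begin{proof}
We may assume that $\|Z\|_{C^3}=\eps_0$. Take $X=X_k\pm Z$ and $0<t\le1$. By \eqref{eq:inward}, the finite difference $z=\U_tu-u$ belongs to $\X(U)$. Since $\U_t$ is unitary, \eqref{eq:w} gives
\[
\E(\U_tu)-\E(u)=\Q(\U_tu)-\Q(u)=\Q(z)+2\langle w,z\rangle .
\]
We have $m(\xi)-1\ge-C(1+|\xi|^2)^{-1}$. Therefore, by \eqref{eq:diff} and Lemma~\ref{l:basic},
\[
\Q(z)\ge-C\|z\|_{H^{-1}}^2\ge-Ckt^2,\qquad
|\langle w,z\rangle|\le Ct\|w\|_{H^{1/2}}\|u\|_{H^{1/2}}\le Ct .
\]
We divide by $t$ and let $t\to0$, with $k$ fixed. By \eqref{eq:virial} we obtain
\[
\int\nabla(X_k\pm Z):T\le C .
\]
Finally, $|\int\nabla X_k:T|\le Ck^{-1}\|u\|_{H^s}^2\le C$ by \eqref{eq:Tbound}.
\end{proof}

The second estimate says that $u$ is band-limited along the flow of $X_k$, up to an error that is bounded in $L^2$. Recall that $\|u\|_2$ itself may be as large as $k^{1/2}$.

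\begin{lemma}\label{l:band}
Let $\U_t$ be the group associated with $X_k$. There is a real function $\psi$ on $\R$, independent of $k$ and $u$, such that $\hat\psi\in C_c^\infty(\R)$ and
\[
u=\int\psi(t)\,\U_tu\dd t+h,\qquad\|h\|_2\le C .
\]
\end{lemma}

\begin{proof}
Let $J$ be the Fourier projection onto $\{m\le4\}$. The operator $AJ$ is bounded uniformly in $k$. We fix $K\ge4\|AJ\|$ and a real even $\hat\psi\in C_c^\infty(\R)$ that equals $1$ on $[-K,K]$. Then $h=(1-\hat\psi(iA))u$ lies in the spectral subspace $\{|iA|\ge K\}$. Hence $h=Ah'$ with $\|h'\|_2\le\|h\|_2/K$, and so $\|Jh\|_2\le\frac14\|h\|_2$.

We truncate the integral by setting
\[
z=u-\int_{-k}^k\psi(t)\,\U_tu\dd t .
\]
Since $\psi$ decays rapidly, $\|z-h\|_2\le C$. Thus $\|Jz\|_2\le\frac14\|z\|_2+C$, and
\begin{equation}\label{eq:Qlow}
\Q(z)\ge3\|z\|_2^2-4\|Jz\|_2^2\ge2\|z\|_2^2-C .
\end{equation}

Now let $-k\le t'\le t\le k$. The polarized forms of \eqref{eq:Tbound} and \eqref{eq:virial} give
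\[
|\Q(\U_tu,\U_{t'}u)-\Q(\U_{t-t'}u,u)|\le C|t'|k^{-1}\|u\|_{H^s}^2\le C|t'| .
\]
Since $t-t'\ge0$, \eqref{eq:inward} and \eqref{eq:w} give $|\Q(\U_{t-t'}u,u)|\le\|w\|_2\|u\|_2\le3$. Consequently
\[
|\Q(\U_tu,\U_{t'}u)|\le C(1+|t|+|t'|)\qquad\text{for }|t|,|t'|\le k .
\]
Expanding $\Q(z)$, we find that $\Q(z)\le C$. The lemma follows from \eqref{eq:Qlow}.
\end{proof}

\section{Proof of Theorem~\ref{t:sup}}\label{s:sup}

For $R\ge1$ we set
\[
M(R)=\sup_{x}\int_{B_R(x)}u^2,\qquad\M_R=\sup_{r\ge R}\frac{M(r)}r<\infty .
\]

\subsection{Preliminary results}

\begin{lemma}\label{l:pressure}
Assume that $|\partial^\nu\psi(x)|\le(R+|x-x_0|)^{-1-|\nu|}$ for $|\nu|\le2$. Then
\[
\Big|\int\varrho\,\Delta\psi\Big|\le CR^{-2s}\M_R .
\]
\end{lemma}

\begin{proof}
We decompose $\psi=\sum_rr^{-1}\chi_r$, where $r=2^jR$ with $j\ge0$, the function $\chi_r$ is supported in $B_{2r}(x_0)$, and $|\partial^\nu\chi_r|\le Cr^{-|\nu|}$. It suffices to show that $|\int\varrho\,\Delta\chi_r|\le Cr^{-2s}M(r)$. This is clear if $s=1$.

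Let $s<1$. The norm $f\mapsto\sup_x\|f\|_{L^2(B_r(x))}$ is translation invariant, so Young's inequality holds for it. Using \eqref{eq:G}, and also \eqref{eq:lap} after an integration by parts, we obtain
\[
\Big|\int u_\tau^2\,\Delta\chi_r\Big|\le CM(r)\min\{r^{-2}\tau^{-2},\tau^{-1}\}.
\]
The integral of the minimum with respect to $\mu$ is $Cr^{-2s}$.
\end{proof}

\begin{lemma}\label{l:local}
For all $x_0\in\RN$ and $R\ge1$,
\[
\int_{B_R(x_0)}u^2\le C+C\int_{B_{2R}(x_0)}\tr S+CR^{-2s}M(R).
\]
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty(B_{2R}(x_0))$ be equal to $1$ on $B_R(x_0)$, with $0\le\chi\le1$ and $|\nabla\chi|\le2/R$. By \eqref{eq:w}, $\int\chi^2u^2\le\E(u,\chi^2u)+3$. If $s=1$, the claim follows at once.

Let $s<1$ and $\chi^y=\chi-\chi(\cdot-y)$. For every $y\in\RN$,
\begin{equation}\label{eq:chiy}
\|\chi^yu\|_2+\|\chi^yu(\cdot-y)\|_2\le CM(R)^{1/2}\min\{1,|y|/R\}.
\end{equation}
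The double integral formula for $\E$ therefore gives
\[
|\E(\chi u)-\E(u,\chi^2u)|=C\Big|\int\frac{\langle\chi^yu,\chi^yu(\cdot-y)\rangle}{|y|^{N+2s}}\dd y\Big|\le CR^{-2s}M(R).
\]
By \eqref{eq:chiy} and \eqref{eq:G} we also have
\[
\|\nabla(\chi u)_\tau-\chi\nabla u_\tau\|_2^2\le CM(R)\min\{\tau^{-1},R^{-2}\tau^{-2}\}.
\]
Integrating with respect to $\mu$ and using \eqref{eq:trS}, we get
\[
s\,\E(\chi u)\le2\int\chi^2\tr S+CR^{-2s}M(R).
\]
These inequalities together prove the lemma.
\end{proof}

\subsection{Conclusion of the proof}
We apply Lemma~\ref{l:force} to $Z=\nabla a$, where $a(x)=(R^2+|x-x_0|^2)^{1/2}$ and $R\ge1$. We have $\|Z\|_{C^3}\le C$. The matrix $D^2a$ is nonnegative, and $D^2a\ge cR^{-1}I$ on $B_{2R}(x_0)$. Lemma~\ref{l:pressure} applies to $\psi=c\Delta a$. Hence
\[
\frac1R\int_{B_{2R}(x_0)}\tr S\le C+CR^{-2s}\M_R .
\]
By Lemma~\ref{l:local}, $M(R)/R\le C+CR^{-2s}\M_R$. We take the supremum over $R\ge R_0$, where $R_0$ is a large constant, and absorb the last term. Since $M$ is nondecreasing, we conclude that
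\begin{equation}\label{eq:AH}
M(R)\le CR\qquad\text{for all }R\ge1 .
\end{equation}
A fixed multiple of $e^Hu$ is again a normalized cluster. Applying \eqref{eq:AH} to it with $R=1$, and using \eqref{eq:heat}, we get
\begin{equation}\label{eq:sup}
\|u\|_\infty\le C .
\end{equation}
In particular, \eqref{eq:AH} also holds for $R<1$. Theorem~\ref{t:sup} follows by scaling.\qed

\section{Estimates away from the unit sphere}\label{s:off}

We first control $u$ in the boundary layer $\Sigma_R$ defined in \eqref{eq:push}.

\begin{lemma}\label{l:layer}
For every $R\ge1$ and $q>2$ we have $\|u\|_{L^q(\Sigma_R)}\le C(R,q)$.
\end{lemma}

\begin{proof}
In this proof the constants may depend on $R$, but not on the integer $n\ge1$. Let $t_R=R/\eps_0$ and
\[
\mathsf P_n(y)=(1-y)^n\sum_{j=0}^{n-1}\binom{n+j-1}jy^j .
\]
The sum is a Taylor polynomial of $(1-y)^{-n}$, and its coefficients add up to at most $4^n$. Thus $\mathsf P_n-1$ is divisible by $y^n$. By \eqref{eq:push} and Lemma~\ref{l:band}, on $\Sigma_R$ we have
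\begin{equation}\label{eq:poly}
u=\mathsf P_n(\U_{t_R/n})u=\int\psi_n(t)\,\U_tu\dd t+\mathsf P_n(\U_{t_R/n})h .
\end{equation}
Here $\psi_n$ is obtained by applying to $\psi$ the polynomial $\mathsf P_n$ of the translation by $t_R/n$.

Since $\hat\psi\in C_c^\infty$, we have $\int(1+|t|)|\psi^{(n)}|\dd t\le C^n$. The factor $(1-y)^n$ acts as an $n$-th order difference with step $t_R/n$, so
\[
\int(1+|t|)|\psi_n(t)|\dd t\le(C/n)^n .
\]
By \eqref{eq:sup}, the part $|t|\le k$ of the integral in \eqref{eq:poly} is bounded pointwise by $a_n:=(C_1/n)^n$, for some constant $C_1$. The part $|t|>k$ has $L^2$ norm at most $(C/n)^nk^{-1}\|u\|_2$. The last term in \eqref{eq:poly} has $L^2$ norm at most $8^n\|h\|_2$. It follows that
\[
\int_{\Sigma_R\cap\{|u|>2a_n\}}u^2\le C^n .
\]
Choose $n_0\ge C_1$, so that $a_n$ decreases to zero for $n\ge n_0$. Splitting $\Sigma_R$ according to the size of $|u|$, we find
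\[
\int_{\Sigma_R}|u|^q\le C^{n_0}\|u\|_\infty^{q-2}+\sum_{n\ge n_0}(2a_n)^{q-2}C^{n+1}.
\]
The series converges because $q>2$.
\end{proof}

Let $g:=(H_0-1)u$, a distribution on $\RN$. By \eqref{eq:w}, $g=w$ in $U$. We fix a smooth radial partition of unity $1=b^\flat+b+b^\sharp$, whose terms are supported in $\{|\xi|\le\frac12\}$, $\{\frac14\le|\xi|\le4\}$ and $\{|\xi|\ge2\}$ respectively. Accordingly, we write
\[
u=u^\flat+v+u^\sharp,\qquad u^\flat=b^\flat(D)u,\quad v=b(D)u,\quad u^\sharp=b^\sharp(D)u .
\]

\begin{lemma}\label{l:off}
For every $q\in(2,\infty)$,
\[
\|(1-\Delta)^{-s}g\|_q+\|u^\flat\|_q+\|u^\sharp\|_q\le C(q).
\]
\end{lemma}

\begin{proof}
Write $\|f\|_*=\|(1-\Delta)^{-s}f\|_q$. By Mikhlin's theorem, $\|H_0f\|_*\le C\|f\|_q$, so $\|g\|_*$ is finite. The same theorem gives $\|u^\flat\|_q+\|u^\sharp\|_q\le C\|g\|_*$, because $m-1$ does not vanish on the supports of $b^\flat$ and $b^\sharp$. It remains to bound $\|g\|_*$.

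\smallskip
{\sc Step 1:} we replace $H_0-1$ by an operator of finite range. Away from the origin, the kernel of $H_0$ is $-c_{N,s}|y|^{-N-2s}$, with $c_{N,1}=0$. Let $\theta$ be smooth and radial, with $\theta=0$ on $B_{1/2}$ and $\theta=1$ outside $B_1$. For $R\ge1$, let $m_R$ be the Fourier transform of $c_{N,s}\theta(y/R)|y|^{-N-2s}$. Then $m_R(\xi)=R^{-2s}m_1(R\xi)$, where $m_1$ is radial and $|\partial^\nu m_1(\xi)|\le C_\nu|\xi|^{-|\nu|}$. Let $c_R$ be the value of $m_R$ on the unit sphere, and set
\[
\mu_R=\frac{m_R-c_R}{m-1},\qquad L=H_0-1+m_R(D)-c_R=(1+\mu_R(D))(H_0-1).
\]
The kernel of $L$ is supported in $\overline B_R$. The function $\mu_R$ is smooth across the unit sphere and satisfies $|\partial^\nu\mu_R(\xi)|\le C_\nu R^{-2s}|\xi|^{-|\nu|}$. Hence $\|\mu_R(D)g\|_*\le CR^{-2s}\|g\|_*$.

\smallskip
{\sc Step 2:} we localize near the boundary. Let $\eta$ be equal to $1$ on $\Sigma_1$ and to $0$ outside $\Sigma_2$, with derivatives bounded independently of $k$. Since $g=w$ in $U$ and $g=Lu-\mu_R(D)g$, we have
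\[
g=(1-\eta)w+\eta L(\mathbf 1_{\Sigma_{R+3}}u)-\eta\,\mu_R(D)g .
\]
Multiplication by $\eta$ is bounded for the norm $\|\cdot\|_*$. Therefore
\[
\|g\|_*\le C\|w\|_q+C\|u\|_{L^q(\Sigma_{R+3})}+CR^{-2s}\|g\|_* .
\]
We fix $R$ so large that the last term can be absorbed, and then apply Lemma~\ref{l:layer}.
\end{proof}

\section{A determinant inequality}\label{s:det}

Let $\varpi(x)=(1+|x|)^{-N-3}$ and $\phi=\phi_0*\varpi$. Here $\phi_0$ is a nonzero, nonnegative, even Schwartz function such that $\hat\phi_0$ is supported in $B_{1/16}$. Then
\[
c\varpi\le\phi\le C\varpi,\qquad|\partial^\nu\phi|\le C_\nu\varpi .
\]
A subscript $\phi$ denotes convolution with $\phi$. We have
\[
T_\phi=S_\phi+PI,\qquad P:=-\tfrac14\Delta\varrho_\phi,\qquad S_\phi\ge0 .
\]
These functions are integrable and bounded, together with all their derivatives. Applying Lemma~\ref{l:force} to $Z=\phi*Z_0$, for all $Z_0$ with $\|Z_0\|_\infty\le1$, we get
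\begin{equation}\label{eq:F}
\|F\|_1\le C,\qquad\text{where }F:=\dv T_\phi .
\end{equation}
If $K$ is homogeneous of degree $-1$ and smooth away from the origin, then $|\partial^\nu(K*\phi)|\le C_K(1+|x|)^{-1-|\nu|}$ for $|\nu|\le2$. Lemma~\ref{l:pressure} and \eqref{eq:AH} then give
\begin{equation}\label{eq:KP}
\|K*P\|_\infty\le C_K .
\end{equation}

The aim of this section is the following estimate.

\begin{propos}\label{p:det}
We have
\[
\re\int|\zeta|^{4-N}\,\wh{\varrho_\phi}(\zeta)\,\overline{\tr\wh{S_\phi}(\zeta)}\dd\zeta\le C .
\]
\end{propos}

Let $\mathsf M$ be an integrable field of real symmetric matrices, with compactly supported Fourier transform. With $\omega=\zeta/|\zeta|$, we define
\[
\B[\mathsf M]=\int|\zeta|^{2-N}\Big(\re\big[\wh{\mathsf M}(\omega,\omega)\,\overline{\tr\wh{\mathsf M}}\,\big]-|\wh{\mathsf M}\omega|^2\Big)\dd\zeta .
\]

\begin{lemma}\label{l:pos}
If $\mathsf M\ge0$, then $\B[\mathsf M]\ge0$.
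\end{lemma}

\begin{proof}
Let $E$ be a two-dimensional subspace of $\RN$. For $y\in E$, let $\mathsf M^E(y)$ be the restriction to $E$ of the quadratic form $\int_{E^\perp}\mathsf M(y+y')\dd y'$. This is a nonnegative $2\times2$ matrix. Its Fourier transform at $\zeta\in E$ is the restriction of $\wh{\mathsf M}(\zeta)$ to $E$.

The polarization of the determinant does not depend on the orthonormal basis of $E$. We may therefore use the basis $(\omega,e)$, where $e\in E$ is a unit vector orthogonal to $\zeta$. Plancherel's theorem gives
\[
0\le(2\pi)^2\int_E\det\mathsf M^E=\int_E\Big(\re\big[\wh{\mathsf M}(\omega,\omega)\overline{\wh{\mathsf M}(e,e)}\,\big]-|\wh{\mathsf M}(\omega,e)|^2\Big)\dd\zeta .
\]
We now average over all rotations of $E$. The measure $\dd\zeta$ on $E$ becomes a positive multiple of $|\zeta|^{2-N}\dd\zeta$ on $\RN$, and $e$ becomes uniformly distributed on the unit sphere of $\omega^\perp$. The averages in $e$ of $\wh{\mathsf M}(e,e)$ and of $|\wh{\mathsf M}(\omega,e)|^2$ are
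\[
\frac{\tr\wh{\mathsf M}-\wh{\mathsf M}(\omega,\omega)}{N-1}\qquad\text{and}\qquad\frac{|\wh{\mathsf M}\omega|^2-|\wh{\mathsf M}(\omega,\omega)|^2}{N-1}.
\]
The terms $|\wh{\mathsf M}(\omega,\omega)|^2$ cancel, and we are left with a positive multiple of $\B[\mathsf M]$.
\end{proof}

\begin{lemma}\label{l:upper}
We have $|\B[T_\phi]|\le C$.
\end{lemma}

\begin{proof}
We write
\[
\B[T_\phi]=\re\int|\zeta|^{-N}\,\wh{T_\phi}\zeta\cdot\overline{\big((\tr\wh{T_\phi})I-\wh{T_\phi}\big)\zeta}\dd\zeta .
\]
Here $\wh{T_\phi}\zeta=-i\hat F$, and $i\zeta|\zeta|^{-N}$ is a real multiple of the Fourier transform of $z/|z|^2$. Hence $\B[T_\phi]$ is a dimensional multiple of $\int F\cdot Y$, where
\[
Y(x)=\int\big((\tr T_\phi)I-T_\phi\big)(x+z)\,\frac z{|z|^2}\dd z .
\]
By \eqref{eq:F}, it is enough to show that $Y$ is bounded.

Fix $x$ and a unit vector $e$. Put $n=z/|z|$ and $Z=(e\cdot n)n$. Both fields are bounded by $1$ and belong to $W^{1,1}_{\rm loc}$, and
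\[
\nabla n=\frac{I-n\otimes n}{|z|}\ge0,\qquad\dv n=\frac{N-1}{|z|}.
\]
For every symmetric matrix $\mathsf M$, a direct computation gives
\[
e\cdot\big((\tr\mathsf M)I-\mathsf M\big)\frac z{|z|^2}=2(e\cdot n)\,\nabla n:\mathsf M-\nabla Z:\mathsf M .
\]
In the following integrals, $T_\phi$, $S_\phi$ and $P$ are evaluated at $x+z$. Integrating by parts and using \eqref{eq:F}, we get
\[
\Big|\int\nabla Z:T_\phi\Big|+\Big|\int\nabla n:T_\phi\Big|\le2\|F\|_1\le C .
\]
By \eqref{eq:KP}, the integrals $\int P\dv n$ and $\int(e\cdot n)P\dv n$ are bounded. It follows that $\int\nabla n:S_\phi\le C$. The last integrand is nonnegative, so
\[
|e\cdot Y(x)|\le2\int\nabla n:S_\phi+2\Big|\int(e\cdot n)P\dv n\Big|+\Big|\int\nabla Z:T_\phi\Big|\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:det}]
We expand $\B[S_\phi+PI]$ and substitute $\wh{S_\phi}(\omega,\omega)=\wh{T_\phi}(\omega,\omega)-\hat P$. This gives
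\begin{align*}
\B[T_\phi]=\B[S_\phi]&+\int|\zeta|^{2-N}\Big(\re\big[\hat P\,\overline{\tr\wh{S_\phi}}\,\big]+|\hat P|^2\Big)\dd\zeta\\
&+(N-2)\re\int|\zeta|^{2-N}\,\wh{T_\phi}(\omega,\omega)\,\overline{\hat P}\dd\zeta .
\end{align*}
As in the previous proof, the last integral is a dimensional multiple of $\int F\cdot\big(P*\frac z{|z|^2}\big)$. It is bounded by \eqref{eq:F} and \eqref{eq:KP}. Since $\hat P=\frac14|\zeta|^2\wh{\varrho_\phi}$, the conclusion follows from Lemmas~\ref{l:pos} and~\ref{l:upper}.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:end}

In this section $p:=\max\{p_N,4\}$. We shall prove that
\begin{equation}\label{eq:goal}
\|u\|_p\le C .
\end{equation}
By \eqref{eq:scale}, this is \eqref{eq:main} for the exponent $p$. All the other cases of Theorem~\ref{t:main} then follow from H\"older's inequality, using Theorem~\ref{t:sup} for larger exponents and the trivial $L^2$ bound for smaller ones.

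\subsection{The case $N\ge4$}
Here $p=4$. The function $|\zeta|^{4-N}$ is a positive multiple of the Fourier transform of $|z|^{-4}$ if $N\ge5$, and of the Dirac mass if $N=4$. The functions $\varrho_\phi$ and $\tr S_\phi$ are nonnegative, and $\varrho_\phi(x)\le C\varrho_\phi(y)$ for $|x-y|\le1$. Proposition~\ref{p:det} therefore implies that
\[
\int\varrho_\phi\tr S_\phi\le C .
\]
Recall that $b$ is supported in an annulus. For $\tau\in[1,2]$, the function $v=b(D)u$ is thus the convolution of $u_\tau$ with a Schwartz kernel, and also the convolution of $\nabla u_\tau$ with a Schwartz kernel. The bounds on these kernels are uniform in $\tau$. By the Cauchy--Schwarz inequality, $v^2\le C\varrho_\phi$ and $v^2\le C\tr S_\phi$. Hence $\|v\|_4\le C$, and \eqref{eq:goal} follows from Lemma~\ref{l:off}.

\subsection{The case $N=2,3$: preliminary results}
Now $p=p_N$. We set
\[
\sigma=\frac{4-N}2\in\Big\{1,\frac12\Big\},\qquad\|f\|_{(\sigma)}^2=\int|\zeta|^{2\sigma}|\hat f|^2\dd\zeta,\qquad W=\phi*u^2 .
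\]
The kernel in Proposition~\ref{p:det} is no longer positive, so we have to compare $\varrho_\phi$ with $\tr S_\phi$. Note that $\|\phi*f\|_{(\sigma)}\le C\min\{\|f\|_1,\|f\|_2,\|f\|_{(\sigma)}\}$.

\begin{lemma}\label{l:compare}
We have
\[
\|\varrho_\phi-sW\|_{(\sigma)}+\big\|\tr S_\phi-\tfrac12\Delta\varrho_\phi-sW\big\|_{(\sigma)}\le C(1+\|u\|_p).
\]
\end{lemma}

\begin{proof}
For a symbol $\beta(\xi,\eta)$ we write
\[
\beta(f,f')(x)=(2\pi)^{-2N}\iint e^{ix\cdot(\xi+\eta)}\beta(\xi,\eta)\hat f(\xi)\hat f'(\eta)\dd\xi\dd\eta .
\]
If $\beta$ is the Fourier transform of a function in $L^1(\R^{2N})$, this operator satisfies H\"older's inequality, by Minkowski's inequality. Put $\alpha=|\xi|^2$ and $\alpha'=|\eta|^2$. With $\kappa$ as in \eqref{eq:bal}, let
\[
\beta_1=\kappa-s,\qquad\beta_2=\tfrac12(\alpha+\alpha')\kappa-\tfrac s2\big(\alpha^s+(\alpha')^s\big).
\]
Testing \eqref{eq:w} with $u$ times a test function gives $uH_0u=u^2+uw$ as distributions on $\RN$. Also, $\tr S-\frac12\Delta\varrho=-\int u_\tau\Delta u_\tau\dd\mu$. Thus, by \eqref{eq:bal},
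\[
\varrho-su^2=\beta_1(u,u),\qquad\tr S-\tfrac12\Delta\varrho-su^2=\beta_2(u,u)+s\,uw .
\]
We have $\|uw\|_1\le3$. If $s=1$, both symbols vanish and the proof is complete.

Let $s<1$ and $\beta\in\{\beta_1,\beta_2\}$. We must estimate $\phi*\beta(u,u)$. Because of the convolution with $\phi$, we may multiply $\beta$ by a smooth cut-off to the strip $|\xi+\eta|\le\frac18$. In particular, $u^\flat$ and $u^\sharp$ do not interact. We consider the other terms in turn.

\smallskip
{\sc Step 1:} the terms containing $v$. In these terms $|\xi|$ and $|\eta|$ range over a compact subset of $(0,\infty)$. The symbol $\beta$ is a smooth function of $(\alpha,\alpha')\in(0,\infty)^2$ that vanishes at $(1,1)$. Hence
\[
\beta=(\alpha^s-1)\beta'+((\alpha')^s-1)\beta''
\]
with smooth $\beta'$ and $\beta''$. So the terms in question can be written as $\tilde\beta'(g,u)+\tilde\beta''(u,g)$, with symbols in $C_c^\infty(\R^{2N})$. Define $q>2$ by $\frac1q+\frac1p=\frac12$. By Lemma~\ref{l:off}, the $L^2$ norm of these terms is at most
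\[
C\|(1-\Delta)^{-s}g\|_q\|u\|_p\le C\|u\|_p .
\]

\smallskip
{\sc Step 2:} the term $\beta(u^\sharp,u^\sharp)$. The function $\beta_2$ is symmetric in $(\alpha,\alpha')$ and vanishes for $\alpha=\alpha'$. It therefore equals $(\alpha-\alpha')^2$ times a smooth homogeneous function of degree $s-2$. We use the variables $\xi$ and $\zeta=\xi+\eta$, and note that $\alpha-\alpha'=\zeta\cdot(2\xi-\zeta)$. For $|\xi|\ge1$ and $|\zeta|\le\frac18$, it follows that
\[
|\partial_\xi^\nu\partial_\zeta^{\nu'}\kappa|+|\partial_\xi^\nu\partial_\zeta^{\nu'}\beta_2|\le C_{\nu,\nu'}|\xi|^{2s-2-|\nu|}.
\]
Since $2s-2<0$, a dyadic decomposition in $\xi$ shows that $\kappa$ and $\beta_2$, smoothly cut off to this region, have integrable kernels. The constant $-s$ in $\beta_1$ contributes only $-s(u^\sharp)^2$. Hence $\|\phi*\beta(u^\sharp,u^\sharp)\|_2\le C\|u^\sharp\|_4^2\le C$.

\smallskip
{\sc Step 3:} the term $\beta(u^\flat,u^\flat)$. Write $f=u^\flat$. We have to estimate
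\[
f^2,\qquad fH_0f,\qquad\int f_\tau\Delta f_\tau\dd\mu,\qquad\int f_\tau^2\dd\mu .
\]
The function $f$ has bounded frequencies and $\|f\|_4\le C$. So the first two expressions are bounded in $L^2$. The third is bounded in $L^2$ as well, because $\|f_\tau\Delta f_\tau\|_2\le C\min\{\tau^{-1},\tau^{-2}\}$. In the fourth, the part $\tau\ge1$ is controlled by $\|f_\tau^2\|_2\le C\tau^{-2}$.

For $\tau<1$, we choose $q\in(2,4)$ such that $\epsilon:=N(\frac12-\frac1q)<s$. Let $1/r=\frac54-\frac1q$. Then $r<\frac43$, so $G_1$ and $\nabla G_1$ belong to $L^r$ when $N\le3$. Young's inequality, scaling and Lemma~\ref{l:off} give
\[
\|f_\tau\|_4+\tau^{-1/2}\|\nabla f_\tau\|_4\le C\tau^{-1+\frac N2(\frac1q-\frac14)} .
\]
Interpolating between $L^2$ and $\dot H^1$, we obtain
\[
\|f_\tau^2\|_{(\sigma)}\le C\|f_\tau\|_4^{2-\sigma}\|\nabla f_\tau\|_4^\sigma\le C\tau^{-2+\frac\sigma2+N(\frac1q-\frac14)}=C\tau^{-1-\epsilon}.
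\]
This is integrable on $(0,1)$ with respect to $\mu$, because $\epsilon<s$.
\end{proof}

The next lemma is an instance of the refined Sobolev inequality of G\'erard, Meyer and Oru \cite{GMO}. We include the short argument.

\begin{lemma}\label{l:gmo}
We have $\int W^{p/2}\le C\|W\|_{(\sigma)}^2$.
\end{lemma}

\begin{proof}
For $r>0$ let $W_r=\theta(D/r)W$, where $\theta\in C_c^\infty$ satisfies $0\le\theta\le1$ and $\theta=1$ on $B_1$. By \eqref{eq:AH} and \eqref{eq:sup}, $\int_{B_R(x)}W\le CR$ for all $x$ and all $R>0$. Hence $\|W_r\|_\infty\le C_2r^{N-1}$ for some constant $C_2$. Chebyshev's inequality, applied to $W-W_r$, gives
\[
|\{W>2C_2r^{N-1}\}|\le Cr^{-2(N-1)}\int_{|\zeta|>r}|\wh W|^2\dd\zeta .
\]
We multiply by $r^{(N-1)p/2-1}$ and integrate in $r$. Since $(N-1)(\frac p2-2)=4-N=2\sigma>0$, the claim follows.
\end{proof}

\subsection{The case $N=2,3$: conclusion}
By Lemma~\ref{l:compare},
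\[
\tr S_\phi=\varrho_\phi+\tfrac12\Delta\varrho_\phi+\mathcal R,\qquad\|\mathcal R\|_{(\sigma)}\le C(1+\|u\|_p).
\]
The Fourier transform of $\varrho_\phi$ is supported in $B_1$. Proposition~\ref{p:det} therefore gives
\[
\tfrac12\|\varrho_\phi\|_{(\sigma)}^2\le C+\|\varrho_\phi\|_{(\sigma)}\|\mathcal R\|_{(\sigma)} .
\]
Using Lemma~\ref{l:compare} once more, we deduce that $\|W\|_{(\sigma)}\le C(1+\|u\|_p)$. On the other hand, $v^2\le CW$. Lemmas~\ref{l:off} and~\ref{l:gmo} then yield
\[
\|u\|_p\le C+\|v\|_p\le C+C\|W\|_{(\sigma)}^{2/p}\le C+C\|u\|_p^{2/p}.
\]
Since $\|u\|_p$ is finite and $2/p<1$, this proves \eqref{eq:goal}, and with it Theorem~\ref{t:main}.\qed

\section{Proof of Theorem~\ref{t:sharp}}\label{s:sharp}

We return to the original variables. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\E(f)\le\|\nabla f\|_2^{2s}\qquad\text{if }\|f\|_2=1 .
\end{equation}

\subsection{Proof of i)}
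By \eqref{eq:jensen} and the min-max principle, the $n$-th eigenvalue of $H_\Omega$ is at most the $s$-th power of the $n$-th Dirichlet eigenvalue of $-\Delta$. It is thus at most $Cn^{2s/N}$. Consequently, $\Pi_k$ has rank at least $ck^{N-1}$ along a sequence $k\to\infty$. For these $k$,
\[
\|\Pi_k\|_{L^2\to L^\infty}^2\ge|\Omega|^{-1}\operatorname{rank}\Pi_k\ge ck^{N-1}.
\]
Let $t=k^{-2s}$. We have $\Pi_k=e^{-tH_\Omega}\Pi_k(e^{tH_\Omega}\Pi_k)$, and the last factor is uniformly bounded on $L^2$. By the rescaled form of \eqref{eq:heat}, $\|e^{-tH_\Omega}\|_{L^p\to L^\infty}\le Ck^{N/p}$. Hence
\[
\|\Pi_k\|_{L^2\to L^\infty}\le Ck^{N/p}\|\Pi_k\|_{L^2\to L^p},
\]
which proves i).

\subsection{Proof of ii)}
Let $\vartheta$ be the polar angle of $y$, let $\ell$ be a large integer and put $\eps=\ell^{-2/3}$. The functions of the form $e^{i\ell\vartheta}f(|y|,z)$ form a reducing subspace for $H_0$ and for $H_\Omega$. Let $e$ be a normalized eigenfunction of $H_\Omega$ with the lowest eigenvalue $\lambda$ in this subspace.

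Take for $f$ a bump function of radius $\eps$ centered at $|y|=1-3\eps$, $z=0$. The corresponding test function is supported in $\Omega$, and its Rayleigh quotient for $-\Delta$ is at most $\ell^2(1+C\eps)+C\eps^{-2}$. Since $\eps^{-2}=\ell^2\eps$, \eqref{eq:jensen} gives
\[
\lambda\le\ell^{2s}(1+C\eps).
\]
On the same subspace of $L^2(\RN)$ we have $-\Delta\ge\ell^2|y|^{-2}$ in the sense of forms. The L\"owner--Heinz inequality then gives $H_0\ge\ell^{2s}|y|^{-2s}$. Therefore $\lambda\ge\ell^{2s}$, and
\[
2s\int_\Omega(1-|y|)|e|^2\le\int_\Omega(|y|^{-2s}-1)|e|^2\le C\eps .
\]
It follows that at least half of the mass of $|e|^2$ lies in $\Omega\cap\{1-|y|\le C\eps\}$. This set has measure at most $C\eps^{N-1}$. By H\"older's inequality,
\[
\|e\|_p\ge c\,\eps^{-(N-1)(\frac12-\frac1p)}=c\,\ell^{\frac{2(N-1)}3(\frac12-\frac1p)} .
\]
Since $k=\lambda^{1/2s}$ is comparable to $\ell$, the proof is complete.\qed

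\end{document}
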